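# Random graph matching with vanishing correlation: a polynomial-time algorithm and a matching low-degree bound

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $(A_e,B_e)$, $e\in\binom{[n]}2$, be independent pairs of Bernoulli$(p)$ variables with correlation $\rho\in(0,1]$, where $1/n\le p\le 1/2$. We observe the graph $A$ and a copy $B^\pi$ of $B$ relabelled by an unknown permutation $\pi$. The goal is to recover $\pi$ exactly. Write
$$d=np=n^a,\qquad s=\mathbb P(B_e=1\mid A_e=1)=\rho+(1-\rho)p .$$
All parameters, including $a$, may depend on $n$. The noise level is $1-s$.

Let $T(x)=x+x^2+2x^3+4x^4+\cdots$ count unlabelled rooted trees by their number of vertices. Its radius of convergence is Otter's constant $\alpha\approx0.338$, and $T(\alpha)=1$ [12]. Since $T(x)/x$ is increasing,
$$\alpha y\le T^{-1}(y)\le y\qquad(0<y\le1).\tag{1}$$

### Previous results

| Reference | Correlation | Average degree | Time |
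|---|---|---|---|
| Mao–Rudelson–Tikhomirov [9] | $1-s\le(\log\log n)^{-6-\delta}$ | $d\ge\log^{13}n$ | $\tilde O(n^2)$ |
| Mao–Rudelson–Tikhomirov [10] | $1-s$ a small constant | $(1+\varepsilon)\log n\le d\le n^{1/(C\log\log n)}$ | $n^{2+o(1)}$ |
| Mao–Wu–Xu–Yu [11] | $\rho^2\ge\alpha+\varepsilon$ | $ds\ge(1+\varepsilon)\log n$ | $n^{C(\varepsilon)}$ |
| Cheng–Wang–Ying [4] | $\rho^2\ge\alpha+\varepsilon$ | as in [11], and $d\le\log^{O(1)}n$ | $n^{2+o(1)}$ |
| Ding–Li [6] | constant $\rho>0$ | $d=n^{a_0+o(1)}$, fixed $a_0>0$ | $n^{C(a_0,\rho)}$ |
| Barak et al. [3] | $s\ge(\log n)^{-o(1)}$ | certain ranges | $n^{O(\log n)}$ |

Ding, Du and Li [5] proved that polynomials of degree $O(1/\rho)$ fail to detect the correlation. For $d=n^{o(1)}$ and $\rho^2\le\alpha-\varepsilon$, they proved the same for degree $\exp(o(\min\{1/a,\sqrt{\log n}\}))$.

To my knowledge, no polynomial-time algorithm for this model was known when $\rho\to0$, or when $\rho^2<\alpha$ and $d=n^{o(1)}$.

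### New results

Algorithms are randomized, know $p$ and $\rho$, read adjacency lists, and use unit-cost arithmetic.

**Theorem 1.** For every $\varepsilon\in(0,1/2)$ there is $C$ such that the following holds whenever $d\ge(\log n)^C$.

**(a)** If $\rho^2\ge(1+\varepsilon)\alpha$, then $\pi$ can be recovered with probability $1-o(1)$ in time $nd(\log n)^C$.

**(b)** If $p\le n^{-\varepsilon}$ and
$$\rho^2\ge(1+\varepsilon)\,T^{-1}\big((\log n)^{-(1-\varepsilon)a}\big),$$
then $\pi$ can be recovered with probability $1-o(1)$ in polynomial time. The time is $n^{1+o(1)}d^2$ if $a\le1/2$, and $n^{\frac32+\frac1{2(1-a)}+o(1)}$ otherwise.

Let $\mathbb P$ be the law of $(A,B^\pi)$ with $\pi$ uniform, and let $\mathbb Q$ be the law of two independent $G(n,p)$ graphs.

**Theorem 2.** Fix $\varepsilon\in(0,1/2)$ and suppose that
$$\rho^2\le(1-\varepsilon)\,T^{-1}\big((\log n)^{-(1+\varepsilon)a}\big).$$
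Then every polynomial $f$ of degree at most $(\log n)^{1+\varepsilon/2}$ in the observed edge indicators satisfies
$$|\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f|\le O_\varepsilon(1)\sqrt{\operatorname{Var}_{\mathbb Q}f}+o(1)\sqrt{\operatorname{Var}_{\mathbb P}f}.$$
In particular, no such polynomial strongly separates $\mathbb P$ from $\mathbb Q$.

The two theorems meet on the curve $T(\rho^2)=(\log n)^{-a}$. They have three main consequences.

1. **Vanishing correlation.** For fixed $a\in(0,1)$ and $\delta>0$, polynomial time suffices when $\rho\ge(\log n)^{-a/2+\delta}$. Thus the noise may tend to $1$, whereas [9] needs it to tend to $0$. For $d\le\sqrt n$ the time is still at most $n^{2+o(1)}$. The exponent $a/2$ matches Theorem 2.
2. **Below Otter's threshold at subpolynomial degree.** For $d=n^{c/\log\log n}$ with fixed $c>0$, every constant $\rho^2>T^{-1}(e^{-c})$ is handled in time $n^{1+o(1)}$. This constant is less than $\alpha$, tends to $0$ as $c\to\infty$, and matches Theorem 2.
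3. **Nearly linear time.** Above Otter's threshold, the time is within a polylogarithmic factor of the input size for all $(\log n)^C\le d\le n/2$.

The exponent $C$ is large and not optimized; smaller polylogarithmic degrees are covered by [4]. Theorem 2 is a low-degree bound for detection, so it is evidence of hardness rather than a bound against all algorithms.

### Method and credit

With $k$ correctly matched vertices, called *seeds*, signed subgraph counts identify every vertex once $T(\rho^2)k^a>1$, roughly speaking. Guessing $k$ seeds, as in [6, 7], costs $n^k$. Instead we build a graph on nearly $\log n$ vertices that is just sparse enough to occur in $A\cap B$. Its initial segments have few embeddings in $A$ and $B$, so all its embeddings can be listed quickly. This gives a short list of seed guesses, one of which is correct.

Several ingredients come from earlier work:

- rare subgraphs as a source of seeds [3];
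- signed tree counts [11], and paths of length $\Theta(\log\log n)$ decorated with seeds [7];
- balanced colour coding [1, 2];
- moment methods for signed subgraph counts [8], and constructions of balanced graphs [13];
- percolation matching [15], and selection among guesses by overlap [6].

The proof of Theorem 2 discards dense subgraphs as in [5]. It does so with a dual certificate, in the spirit of [14], instead of conditioning.

## 2. Patterns

Throughout, $n$ is large, "whp" means with probability $1-o(1)$, and implied constants depend only on $\varepsilon$. Put
$$\ell=\log\log n,\qquad b=1-a,\qquad q=ps,\qquad \eta=\varepsilon^2/3 .$$
In proving Theorem 1 we name the vertices of the second graph so that $\pi$ is the identity.

If $a<\ell^{-2}$ in part (b), then (1) gives $\rho^2\ge(1+\varepsilon/2)\alpha$, so part (a) applies with $\varepsilon/2$. Two cases remain.

* **Unseeded case (part (a)).** Put $k=0$, $\theta=0$ and $y=1$.
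* **Seeded case (part (b) with $a\ge\ell^{-2}$).** Here $b\ge\varepsilon$. Put $\theta=(1-\eta)a/b$ and $y=(\log n)^{-(1-\varepsilon)a}$. Let $k$ be an integer between $(\log n)^{1-\eta}$ and $2(\log n)^{1-\eta}$, to be fixed in Section 5.

In both cases
$$\rho^2\ge(1+\varepsilon)T^{-1}(y)\ge\alpha y,\qquad s\ge\rho\ge1/\log n,\qquad np^{1+\theta}\ge d^{\eta}.\tag{2}$$

Let $T_h$ be the truncation of $T$ to degree $h$. Fix $h=h(\varepsilon)$ with $1-T_h(\alpha)\le\alpha\varepsilon/4$. The function $(T(x)-T_h(x))/x$ is increasing, so $T_h(x)\ge(1-\varepsilon/4)T(x)$ for $x\le\alpha$. Hence
$$T_h(\rho^2)\ge(1+\varepsilon)T_h(T^{-1}(y))\ge(1+\varepsilon/2)y.\tag{3}$$

Let $L=\lceil7\ell/\log(1+\varepsilon/2)\rceil$. A *pattern* is built from a path $z_0z_1\cdots z_L$ with root $z_0$, together with $k$ labelled seed vertices. For each $t\in[L]$:

* identify $z_t$ with the root of a rooted tree $\tau_t$ having at most $h$ vertices;
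* join $z_t$ to a set $I_t$ of exactly $i_t=\lfloor t\theta\rfloor-\lfloor(t-1)\theta\rfloor$ seeds.

The vertices of the trees $\tau_t$ are called *free*. They induce a tree of maximum degree at most $h+1$, and every edge of the pattern has a free endpoint. A pattern with $K$ free vertices has $K+R$ edges, where $R=\lfloor L\theta\rfloor$. Isomorphisms and automorphisms must fix the root and each seed.

**Lemma 3.** For every set $U$ of free vertices, at most $(1+\theta)|U|$ edges have all their free endpoints in $U$.

*Proof.* Such an edge either joins a vertex of $U$ to its parent, or joins some $z_t\in U$ to a seed. Consider a maximal run $z_{t+1},\dots,z_{t'}$ in $U$. It carries $\lfloor t'\theta\rfloor-\lfloor t\theta\rfloor$ seed edges. If $t=0$, this is at most $(t'-t)\theta$. If $t>0$, it is at most $(t'-t)\theta+1$, but then the parent edge of $z_{t+1}$ is not counted. Summing over runs proves the claim. ∎

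**Lemma 4.** There are $K\le hL$ and a family $\mathcal H$ of $D$ pairwise non-isomorphic patterns, each with $K$ free vertices, such that, with $r=\rho^{K+R}$,
$$r^2D\ge\log^5n,\qquad D\le\exp(O(\ell+\theta\ell^2)).$$

*Proof.* The sum of $\rho^{2\cdot\#\text{edges}}$ over all sequences $(\tau_t,I_t)_{t\le L}$ is
$$Z=T_h(\rho^2)^L\prod_{t=1}^L\binom{k}{i_t}\rho^{2i_t}.$$
In the unseeded case the product over $t$ equals $1$.

In the seeded case, $i_t=O(1)$ and $k\rho^2\ge\alpha(\log n)^{b-\eta}$. So the product is at least $(\log n)^{(b-2\eta)R}$. Moreover,
$$\theta(b-2\eta)\ge(1-\eta-2\eta/\varepsilon)a\ge(1-\varepsilon)a.$$
Since $R\ge L\theta-1$, the product is at least $y^{-L}/\log n$.

In both cases (3) gives $Z\ge(1+\varepsilon/2)^L/\log n\ge\log^6n$. Some value of $K$ contributes at least $Z/(hL)$. Each isomorphism class arises from at most $hL$ sequences, because the position of $z_L$ determines the sequence. Take one pattern from each class with $K$ free vertices. Then $r^2D\ge Z/(hL)^2\ge\log^5n$.

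Finally, the total number of sequences is at most $O(1)^Lk^R$. ∎

Since $\theta\ell^2=o(\log d)$, we have
$$D\le(\log n)^{O(1)}d^{o(1)},\quad\text{and }D\le(\log n)^{O(1)}\text{ in the unseeded case}.\tag{4}$$
The family $\mathcal H$ and the numbers $\operatorname{aut}(H)$ can be computed within the same bounds, by listing all sequences and using canonical forms of vertex-labelled rooted trees.

## 3. Signatures

Put $\bar A_e=(A_e-p)/\sqrt{p(1-p)}$ and $\bar A_\Gamma=\prod_{e\in\Gamma}\bar A_e$, and similarly for $B$.

Fix a tuple $S$ of $k$ distinct vertices, and let $V=[n]\setminus S$. A *copy of $H$ at $u\in V$* is the edge set of the image of $H$ under an injection into $[n]$ that sends the root to $u$ and seed $i$ to $S_i$. There are $(n-k-1)_K/\operatorname{aut}(H)$ such copies, where $(x)_K$ is the falling factorial.

Draw $\lceil8\exp(K+1)(K+2)\log n\rceil$ independent uniform colourings $[n]\to[K+1]$. For a $(K+1)$-set $X$, let $w(X)$ be the number of colourings injective on $X$, divided by its expectation. One colouring is injective on $X$ with probability at least $\exp(-K-1)$. By Chernoff's inequality and a union bound, all $w(X)$ lie in $[1/2,2]$ with probability at least $1-2/n$.

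Let $w(\Gamma)$ be the weight of the set formed by the root and the free vertices of $\Gamma$. The *signature* of $u$ has coordinates
$$W^A_H(u)=\sqrt{\operatorname{aut}(H)/n^K}\sum_{\Gamma\text{ copy of }H\text{ at }u}w(\Gamma)\bar A_\Gamma,\qquad H\in\mathcal H .$$
Define $W_H^B$ in the same way, using a tuple $S'$ and independent colourings. Put
$$\Phi(u,v)=\sum_{H\in\mathcal H}W^A_H(u)W^B_H(v).$$

**Computation.** Fix $H$ and a colouring $\chi$. For a rooted subtree of the non-seed part of $H$, and a colour set $Y$, let $t_Y(x)$ be the signed sum over embeddings into $V$ that send its root to $x$ and use each colour of $Y$ exactly once and no other colour. Seed edges are included in the products.

For a single vertex with seed set $I$, this is $\mathbf 1\{Y=\{\chi(x)\}\}\prod_{i\in I}\bar A_{xS_i}$. Attaching a child subtree with table $t'$ gives the table
$$\sum_{Y=Y_1\sqcup Y_2}t_{Y_1}(x)\sum_{x'\in V\setminus\{x\}}\bar A_{xx'}\,t'_{Y_2}(x').$$
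Multiplying a vector by $\bar A$ takes $O(n+|E(A)|)$ operations, because $\bar A$ is a sparse matrix plus a rank-one matrix. Since $K=O(\ell)$, all signatures in $A$ are computed in time $D(\log n)^{O(1)}(n+|E(A)|)$.

**Proposition 5.** Suppose $S'=S$ and $C$ is large enough. Then whp, uniformly in $S$, for all $u,v\in V$,
$$\Phi(u,v)\ge rD/10\iff u=v .$$

*Proof.* Fix colourings for which all weights lie in $[1/2,2]$. Fix $u,v$ and write $\Phi=\Phi(u,v)$.

We have $\mathbb E\bar A_\Gamma\bar B_{\Gamma'}=r\mathbf 1\{\Gamma=\Gamma'\}$. If $u=v$, this gives $\mathbb E\Phi\ge rD/5$. If $u\ne v$, then $\Gamma=\Gamma'$ forces $v$ to be a free vertex of $\Gamma$, so $0\le\mathbb E\Phi\le4rDK/n$.

Let $m=2\lceil2\log n\rceil$. We will prove
$$\mathbb E(\Phi-\mathbb E\Phi)^m\le(32m^2\sqrt D)^m.\tag{5}$$
By Lemma 4 and Markov's inequality, (5) implies
$$\mathbb P(|\Phi-\mathbb E\Phi|\ge rD/20)\le\big(640m^2/\log^{5/2}n\big)^m\le n^{-4}.$$
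A union bound over $u,v$ then proves the proposition.

*Step 1: expansion.* The moment is a sum over patterns $H_1,\dots,H_m$, copies $\Gamma_{2i-1}$ of $H_i$ at $u$, and copies $\Gamma_{2i}$ of $H_i$ at $v$. Apart from weights and normalizing factors, the summand is
$$\mathbb E\prod_{i=1}^m(X_i-\mathbb EX_i),\qquad X_i=\bar A_{\Gamma_{2i-1}}\bar B_{\Gamma_{2i}}.\tag{6}$$
Let $m_e$ and $m_x$ be the numbers of these $2m$ copies containing an edge $e$ or a vertex $x$.

The quantity (6) vanishes if some $m_e=1$. It also vanishes if some $\Gamma_{2i-1}\cup\Gamma_{2i}$ shares no edge with the other copies. Discard these terms.

For $i+j\ge2$ we have $|\mathbb E\bar A_e^i\bar B_e^j|\le p^{1-(i+j)/2}$, since both variables have unit variance and are bounded by $p^{-1/2}$. Also $|\mathbb EX_i|\le1$. Expanding the product shows that (6) is at most
$$2^m\prod_{e:\,m_e\ge2}p^{1-m_e/2}$$
in absolute value. The colouring weights contribute at most $4^m$.

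*Step 2: good copies.* Call a used vertex $x\in V$ *heavy* if $m_x\ge3$ or $x\in\{u,v\}$, and *light* otherwise. Because no edge has multiplicity one:

$(*)$ A light vertex is a free vertex of exactly two copies, and these copies have the same edges at that vertex.

Call a copy *good* if all its free vertices are light, and *bad* otherwise.

The free part of a good copy $\Gamma_i$ is connected. So by $(*)$, a single other copy $\Gamma_j$ contains all its free vertices and all its edges. All patterns have the same numbers of edges and of free vertices. Hence $\Gamma_j=\Gamma_i$, with the same free vertices, root and pattern. These two copies share no edge or free vertex with any third copy.

The good copies therefore define a partial matching of $[2m]$. By Step 1, it contains no pair $\{2i-1,2i\}$. There are at most $(2m)^{2m}$ such matchings. Fix one, and let $g$ be the number of bad copies.

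Identifying $2i-1$ with $2i$ turns the matching into a loopless multigraph on $[m]$, with maximum degree at most two and $m-g/2$ edges. It has $g/2$ path components (including isolated vertices) and at most $m/2$ cycles. The pattern is constant on each component, so there are at most $D^{(m+g)/2}$ choices of patterns. Fix these too.

For an upper bound, we sum separately over the location of each good pair and over the locations of the bad copies. A good pair of pattern $H$ has normalizing factor $\operatorname{aut}(H)/n^K$ and at most $n^K/\operatorname{aut}(H)$ locations. It contributes at most $1$.

*Step 3: the weight of bad copies.* Sum over the injections defining the bad copies. The normalizing factor is then at most $n^{-gK/2}$.

A *slot* is a pair consisting of a bad copy and a free vertex of its pattern. An *overlap type* records which of the $gK$ slots have the same image, and which map to $u$ or to $v$. Consider a type with $j$ slots at heavy vertices and $\nu$ distinct images outside $\{u,v\}$. Then $j\ge g$, and the type contributes at most
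$$n^{\nu-gK/2}\prod_ep^{1-m_e/2}.\tag{7}$$

Put $\lambda(e)=1-2/m_e$. Put $\lambda(x)=1-2/m_x$ for $x\notin\{u,v\}$, and $\lambda(u)=\lambda(v)=1$. In each copy, $\lambda(e)\le\lambda(x)$ for every free endpoint $x$ of $e$. Apply Lemma 3 to the sets $\{x\text{ free}:\lambda(x)\ge t\}$ and integrate over $t\in(0,1]$. This gives, in each copy,
$$\sum_e\lambda(e)\le(1+\theta)\sum_{x\text{ free}}\lambda(x).$$
The sum of $\lambda$ over all slots equals $gK-2\nu$, and it is at least $j/3$. Summing the last display over bad copies gives
$$\sum_e(m_e-2)\le(1+\theta)(gK-2\nu).$$
By (2), the quantity (7) is therefore at most
$$(np^{1+\theta})^{-(gK-2\nu)/2}\le d^{-\eta j/6}.$$

*Step 4: counting overlap types.* Let $M=2mK+2$. There are at most $M^{2j}$ ways to choose the $j$ heavy slots and their identifications with one another and with $u,v$.

Delete the heavy slots from the $g$ trees of free vertices. Each tree contains a heavy slot, so at most $(h+1)j$ components remain. Each light slot has a unique partner with the same image. Choose the partner of one slot in each component, in at most $M$ ways per component. By $(*)$, adjacent light slots have adjacent partners. Exploring each component, we thus have at most $h+1$ choices for every further partner.

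So there are at most $M^{(h+3)j}(h+1)^{gK}$ types.

*Step 5: summation.* For $g\ge1$, the bad copies together with the factor $D^{g/2}$ contribute at most
$$\sum_{j\ge g}\Big(D\,M^{h+3}(h+1)^K\,d^{-\eta/6}\Big)^j\le1 .$$
Indeed, by (4) the bracket is at most $(\log n)^{O(1)}d^{-\eta/6+o(1)}$, which is at most $1/2$ when $C$ is large. For $g=0$ the contribution is $1$.

The moment is thus at most $2^m4^m(2m)^{2m}D^{m/2}$. This is (5). ∎

## 4. Matching from seeds, and proof of Theorem 1(a)

Say that $(u,v)$ *passes* if $\Phi(u,v)\ge rD/10$. The following procedure avoids testing all pairs.

**Procedure Match$(S,S')$.**

1. Compute the signatures and set $\sigma(S_i)=S_i'$. From now on work in $A-S$ and $B-S'$.
2. Test the first vertex $u_0$ of $A-S$ against all vertices of $B-S'$. Match it to a vertex that passes, if there is one, and put it in a queue.
3. Repeatedly remove a vertex $u$ from the queue. For each unmatched neighbour $x$ of $u$, make one *attempt*: test $x$ against all neighbours of $\sigma(u)$. If some vertex $v$ passes, set $\sigma(x)=v$ and enqueue $x$.
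4. Stop when the queue is exhausted or after $\lceil2n/s\rceil$ attempts. Return $\sigma$ if it is a permutation.

**Lemma 6.** If both graphs have maximum degree at most $2d$, every call takes time $ndD(\log n)^{O(1)}$. For each fixed $S$, Match$(S,S)$ returns the identity whp, uniformly in $S$. This event is independent of $(A_e,B_e)_{e\subset S}$.

*Proof.* An attempt costs $O(dD)$ and $s\ge1/\log n$, which gives the time bound. The outcome does not depend on pairs inside the seed sets, which gives independence.

By Proposition 5, whp the run coincides with an ideal run in which $(u,v)$ passes exactly when $u=v$. In the ideal run, an attempt along an edge $ux$ of $A$ succeeds exactly when $B_{ux}=1$. No edge is tried twice. Conditionally on $A$ and on the past, each attempt therefore succeeds with probability $s$.

There are fewer than $n$ successes, so by Chernoff's inequality the limit on attempts is reached with probability $o(1)$. If it is not reached, the run matches the whole component of $u_0$ in $(A\cap B)-S$. This graph is $G(n-k,q)$ with $nq\gg\log n$, so it is connected whp. ∎

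Both maximum degrees are at most $2d$ whp. In the unseeded case, one call with empty tuples proves Theorem 1(a), by (4) and after enlarging $C$. ∎

## 5. Finding seeds, and proof of Theorem 1(b)

We are now in the seeded case. Define $\gamma$ by
$$nq^\gamma=\log^3n.$$
Then $\gamma<1/b\le1/\varepsilon$, and
$$\gamma-1=\frac{\log(nq)-3\ell}{\log(1/q)}\ge a-\frac{4\ell}{\log n}\ge\frac1{2\ell^2}.$$

Let $k$ be the least integer $k\ge(\log n)^{1-\eta}$ for which the fractional part $\{\gamma k\}$ is at most $\gamma-1$. This condition is automatic if $\gamma\ge2$. If $\gamma<2$, it holds whenever $\lfloor(\gamma-1)k\rfloor>\lfloor(\gamma-1)(k-1)\rfloor$, which happens once in every $O(\ell^2)$ consecutive integers. Hence $k\le2(\log n)^{1-\eta}$, as required.

Put
$$E_t=\min\Big\{\binom t2,\lfloor\gamma t\rfloor\Big\},\qquad e_t=E_t-E_{t-1},\qquad\delta_t=\gamma t-E_t\ge0,\qquad t_0=\lfloor2\gamma\rfloor+1.$$
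For $t\le t_0$ we have $E_t=\binom t2$. For $t>t_0$ we have $E_t=\lfloor\gamma t\rfloor$, $\delta_t<1$ and $1\le e_t\le t_0$.

Define a graph $F$ on $[k]$ by joining each $t$ to $t-1,\dots,t-e_t$. Its first $t$ vertices span $E_t$ edges, its first $t_0$ vertices form a clique, and consecutive vertices are adjacent.

**Lemma 7.** Every $U\subset[k]$ spans at most $\gamma|U|$ edges of $F$.

*Proof.* Let $\psi(U)=\gamma|U|-|E(F[U])|$, so that $\psi(\emptyset)=0$. We prove that $\psi(U)\ge\min\{\delta_t,1\}$ for nonempty $U$, by induction on $t=\max U$.

For $t\le t_0+1$ there are three possibilities.

* If $U=[t]$, then $\psi(U)=\delta_t$.
* If $u=|U|\le t_0-1$, then $\psi(U)\ge u(\gamma-\frac{u-1}2)\ge1$. For $u=1$ this uses $\gamma>1$, and for $u\ge2$ it uses $u\le2\gamma$.
* Otherwise $t=t_0+1$ and $U=[t]\setminus\{i\}$ for some $i\le t_0$. The vertex $i$ has at least $t_0-1\ge\gamma$ neighbours in $[t]$, so $\psi(U)\ge\psi([t])=\delta_t$.

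For $t\ge t_0+2$, put $U'=U\setminus\{t\}$ and note that $\gamma-e_t=\delta_t-\delta_{t-1}$. If $t-1\in U'$, then $\psi(U')\ge\delta_{t-1}$, so $\psi(U)\ge\psi(U')+\gamma-e_t\ge\delta_t$. Otherwise $t$ has at most $e_t-1$ neighbours in $U'$. Since $\psi(U')\ge0$, we get $\psi(U)\ge\gamma-e_t+1\ge\delta_t$. ∎

An *embedding* of $F$ in a graph is a tuple $S$ of distinct vertices such that $S_iS_j$ is an edge for every $ij\in E(F)$. Let $\mu=(n)_kq^{E_k}$.

**Lemma 8.** The following hold whp.

1. $A\cap B$ contains $(1+o(1))\mu$ embeddings of $F$.
2. Each of $A$ and $B$ contains at most $n^{o(1)}\min\{d,1/p\}$ embeddings.
3. All these embeddings can be listed within the time bound of Theorem 1(b).

*Proof.* Let $X$ count embeddings in $A\cap B\sim G(n,q)$, so that $\mathbb EX=\mu$. Take two independent uniform tuples $S,S'$ of distinct vertices. The set $\{i:S'_i\in S\}$ equals a given $U$ with probability at most $(k/n)^{|U|}$. In that case the two images of $F$ share at most $\gamma|U|$ edges, by Lemma 7. Hence
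$$\frac{\mathbb EX^2}{\mu^2}\le\sum_{U\subset[k]}\Big(\frac{k}{nq^\gamma}\Big)^{|U|}=\Big(1+\frac k{\log^3n}\Big)^k=1+o(1).$$
Chebyshev's inequality gives claim 1.

Let $N_t$ count embeddings in $A$ of the subgraph of $F$ on $[t]$. Then $\mathbb EN_t\le n^tp^{E_t}$. The number $np^\gamma=s^{-\gamma}\log^3n$ lies between $1$ and $(\log n)^{O(1)}$, and $k\ell=o(\log n)$. So for $t_0<t\le k$,
$$\mathbb EN_t\le(np^\gamma)^tp^{-\delta_t}\le n^{o(1)}p^{-\delta_t}\le n^{o(1)}/p.$$
By the choice of $k$, also $p^{-\delta_k}\le p^{1-\gamma}=d/(np^\gamma)\le d$. Markov's inequality gives claim 2.

List the embeddings one vertex at a time, extending each partial embedding by scanning the neighbours of its last vertex. When the degrees are at most $2d$, this costs $n^{o(1)}d\sum_tN_t$. The terms with $t>t_0$ contribute $n^{1+o(1)}$ in expectation.

For $t\le t_0$ we have $\mathbb EN_t\le n^{t-b\binom t2}$. If $b\ge1/2$, this is at most $nd$. In general, maximizing the quadratic in $t$ gives
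$$a+t-b\binom t2\le1-b+\frac1{2b}+\frac12+\frac b8\le\frac32+\frac1{2b}.$$
Markov's inequality gives claim 3. The same arguments apply to $B$. ∎

**Lemma 9.** Whp the identity is the unique permutation maximizing the overlap $\sum_eA_eB_{\sigma(e)}$.

*Proof.* A permutation $\sigma$ that moves $j$ vertices moves at least $j(n-2)/2$ pairs. For each moved pair put $Y_e=A_e(B_e-B_{\sigma(e)})$. Then $|Y_e|\le1$, $\mathbb EY_e\ge\rho p/2$ and $\mathbb EY_e^2\le p$. Hence
$$\mathbb E\exp(-\rho Y_e/4)\le\exp(-\rho^2p/16).$$
Colour the moved pairs with three colours so that $e$ and $\sigma(e)$ always differ. Within a colour class the $Y_e$ are independent. Hölder's inequality gives
$$\mathbb P\Big(\sum_eY_e\le0\Big)\le\mathbb E\exp\Big(-\frac\rho{12}\sum_eY_e\Big)\le\exp\big(-j(n-2)\rho^2p/96\big).$$
At most $n^j$ permutations move $j$ vertices, and $\rho^2d\gg\log n$. A union bound completes the proof. ∎

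**The algorithm.**

1. List all embeddings of $F$ in $A$ and in $B$.
2. Retain each embedding in $A$ independently with probability $\min\{1,(\log n)/\mu\}$.
3. Run Match$(S,S')$ for every retained $S$ and every embedding $S'$ in $B$, using the same colourings in all calls.
4. Output a returned permutation of largest overlap.

*Correctness.* Call a tuple $S$ *successful* if Match$(S,S)$ returns the identity. Whether $S$ embeds $F$ in $A\cap B$ depends only on pairs inside $S$. By the independence in Lemma 6, the expected number of unsuccessful embeddings in $A\cap B$ is $o(\mu)$.

By Markov's inequality and Lemma 8, whp there are at least $\mu/2$ successful embeddings in $A\cap B$. One of them is retained with probability at least $1-n^{-1/2}$. The identity is then among the returned permutations, and by Lemma 9 it is selected.

*Running time.* The expected number of retained embeddings is at most $s^{-E_k}\log n=n^{o(1)}$. So whp there are at most $n^{o(1)}\min\{d,1/p\}$ calls. Each costs $n^{1+o(1)}d$, including the computation of its overlap. Their total cost is $n^{1+o(1)}\min\{d^2,n\}$. Together with Lemma 8, this proves Theorem 1(b). ∎

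**Remark.** The algorithm also solves the detection problem of Theorem 2. Stop it at its time bound, and accept if it outputs a permutation with overlap at least $\binom n2q/2$. Under $\mathbb P$ this happens whp. Under $\mathbb Q$, each permutation has overlap $\operatorname{Bin}(\binom n2,p^2)$. Since $p^2=o(q)$ and $nq\gg\log n$, Chernoff's inequality and a union bound show that whp no permutation reaches the threshold.

## 6. Proof of Theorem 2

Put
$$\Delta=(\log n)^{1+\varepsilon/2},\qquad\kappa=(\log n)^{-1/2},\qquad\beta=1-a-\kappa.$$
For an edge set $J$, let $v(J)$ be the number of vertices it covers. Call $J$ *dense* if $v(J)<\beta|J|$, and *admissible* if it has no dense subset.

**Lemma 10.** There is a function $\xi$ of the aligned pair $(A,B)$ with $\mathbb E\xi=1$ and $\operatorname{Var}\xi=o(1)$ such that, for all edge sets with $|H|,|H'|\le\Delta$,
$$\mathbb E[\xi\bar A_H\bar B_{H'}]=\rho^{|H|}\,\mathbf 1\{H=H'\text{ and }H\text{ is admissible}\}.\tag{8}$$

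*Proof.* The law of $(A_e,B_e)$ has density $1+\rho\bar A_e\bar B_e$ with respect to the product of its marginals. This density is positive, since $\bar A_e\bar B_e\ge-1$ and $\rho\le\sqrt\alpha<0.6$. Put
$$\zeta_e=\frac{\rho\bar A_e\bar B_e}{1+\rho\bar A_e\bar B_e}.$$
Then $\mathbb E\zeta_e=\mathbb E\zeta_e\bar A_e=\mathbb E\zeta_e\bar B_e=0$ and $\mathbb E\zeta_e\bar A_e\bar B_e=\rho$.

The probability of each of the four outcomes differs from its value under the product law by $\rho p(1-p)$. The two agreeing outcomes each have probability at least $\rho p(1-p)$. The other two each have probability $(1-\rho)p(1-p)$. Thus
$$\mathbb E\zeta_e^2\le2\rho p+\frac{2\rho^2p}{1-\rho}\le3p.$$

The products $\zeta_J=\prod_{e\in J}\zeta_e$ are orthogonal, and
$$\mathbb E[\zeta_J\bar A_H\bar B_{H'}]=\rho^{|H|}\mathbf 1\{J\subset H=H'\}.$$
Define
$$c_J=\sum_{J'\subset J}(-1)^{|J\setminus J'|}\mathbf 1\{J'\text{ admissible}\},\qquad\xi=\sum_{|J|\le\Delta}c_J\zeta_J .$$
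Möbius inversion gives (8), and $\mathbb E\xi=c_\emptyset=1$.

We claim that every nonempty $J$ with $c_J\ne0$ is dense. If some edge of $J$ lay in no minimal dense subset of $J$, toggling that edge would cancel all terms of $c_J$. So $J$ is a union of minimal dense sets. The function $\varphi(J)=v(J)-\beta|J|$ is submodular. If $J_1$ is dense and $J_2\not\subset J_1$ is minimal dense, then $\varphi(J_1\cap J_2)\ge0$, so
$$\varphi(J_1\cup J_2)\le\varphi(J_1)+\varphi(J_2)-\varphi(J_1\cap J_2)<0 .$$
The claim follows by induction.

There are at most $n^{\beta t}t^{2t}$ dense sets with $t$ edges, and $|c_J|\le2^{|J|}$. Therefore
$$\operatorname{Var}\xi\le\sum_{1\le t\le\Delta}n^{\beta t}t^{2t}(12p)^t\le\sum_{t\ge1}(12\Delta^2n^{-\kappa})^t=o(1).\qquad∎$$

**Lemma 11.** We have $\sum_{[H]}\rho^{2|H|}=O(1)$, where the sum is over isomorphism classes of admissible graphs with at most $\Delta$ edges and no isolated vertices.

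*Proof.* Put $x=\rho^2<1/2$. Since $T(x)/x$ is increasing, the hypothesis gives
$$T(x)\le(1-\varepsilon)(\log n)^{-(1+\varepsilon)a}.\tag{9}$$
The sum is at most $\prod(1-x^{|H|})^{-1}\le\exp(2\sum x^{|H|})$, where both the product and the last sum run over the connected classes. So it suffices to bound the sum over connected classes. Trees contribute at most $T(x)/x\le1/\alpha$.

Every other connected graph is obtained by attaching rooted trees to its 2-core. A core with $t$ edges has $v\le t$ vertices. The graphs with that core therefore contribute at most $x^t(T(x)/x)^v\le T(x)^t$.

To count cores, number their vertices in order of discovery during the following exploration, begun at any vertex. Start at the earliest discovered vertex that has an unused edge, and walk along unused edges until reaching an already discovered vertex. Repeat until no unused edge remains. A walk cannot get stuck, since all degrees are at least two.

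Each walk adds one more edge than new vertices, so there are $c=t-v+1$ walks. The core is determined by their starting vertices, lengths and final vertices. The starting vertices form a nondecreasing sequence. Hence the number of cores with given $t$ and $c$ is at most
$$\binom{v+c-1}{c}\binom{t-1}{c-1}v^c\le\binom tc^2t^c .$$

Admissibility gives $c\le(a+\kappa)t+1$. With $z=\varepsilon/4$, use $\binom tc\le(1+z)^tz^{-c}$ and sum over the at most $t$ values of $c$. The connected graphs with a cycle contribute at most
$$\sum_{t\ge1}\frac{t^2}{z^2}\Big[(1+z)^2(\Delta/z^2)^{a+\kappa}\,T(x)\Big]^t .$$
For large $n$ we have $\Delta/z^2\le(\log n)^{1+\varepsilon}$, and $\kappa\ell\to0$. By (9), the bracket is at most $(1+o(1))(1+z)^2(1-\varepsilon)$. This is at most a constant smaller than $1$, so the series is $O(1)$. ∎

To finish, expand $f$ in the $\mathbb Q$-orthonormal basis:
$$f=\sum_{|H|+|H'|\le\Delta}\hat f(H,H')\,\bar A_H\,\overline{B^\pi}_{H'} .$$
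Let $N_H$ be the number of edge sets on $[n]$ isomorphic to $H$. The permutation $\pi$ is independent of $(A,B)$, and it maps $H$ to a given isomorphic edge set with probability $1/N_H$. By (8),
$$\mathbb E[\xi f]-\mathbb E_{\mathbb Q}f=\sum_{\substack{[H]\text{ admissible}\\1\le|H|\le\Delta}}\frac{\rho^{|H|}}{N_H}\sum_{H_1,H_2\cong H}\hat f(H_1,H_2).$$
The inner sum has $N_H^2$ terms. By Cauchy–Schwarz and Lemma 11, the right side is $O(1)\sqrt{\operatorname{Var}_{\mathbb Q}f}$ in absolute value. By Lemma 10,
$$|\mathbb E[\xi f]-\mathbb E_{\mathbb P}f|=|\operatorname{Cov}(\xi,f)|\le o(1)\sqrt{\operatorname{Var}_{\mathbb P}f}.$$
The triangle inequality proves Theorem 2. ∎
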